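\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dl}{\frac{d\lambda}{\lambda}}
\newcommand{\fish}{\textsf{FiSh}}
\newcommand{\fishmonger}{\textsf{Fishmonger}}
\newcommand{\PCSA}{\textsf{PCSA}}
\newcommand{\Dartboard}{\textsf{Dartboard}}
\allowdisplaybreaks

\title{The Exact Cost of Mergeable Cardinality Estimation:\\ \PCSA{} Is Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

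\begin{document}
\maketitle

\begin{abstract}
The \emph{Fisher-Shannon} (\fish) number of a cardinality sketch is the ratio of its entropy to its normalized Fisher information. Pettie and Wang showed that Flajolet and Martin's \PCSA{} has \fish-number $H_0/I_0\approx 1.98016$ and that no \emph{linearizable} sketch does better. They conjectured that no \emph{mergeable} sketch does better.

\medskip
We prove the conjecture and two stronger statements.
\begin{itemize}
\item Every mergeable sketch has \fish-number at least $H_0/I_0$. On a range of cardinalities of logarithmic width $d$ the bound holds up to a factor $1-O(1/d)$. The previous factor, for linearizable sketches only, was $1-O(d^{-1/4})$.

\item Aggregated over all scales, the entropy of a finite mergeable sketch is at least $H_0$ times its expected number of state changes, and its Fisher information is at most $I_0$ times that number. Both bounds are attained together only by sketches made of independent bits, as \PCSA{} is.

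\item The bound extends to arbitrary estimators and to $(\epsilon,\delta)$-guarantees. Let $z_\delta$ be the two-sided Gaussian $\delta$-quantile. As $\epsilon\to0$, the optimal expected size of a mergeable $(\epsilon,\delta)$-approximate sketch in the \textsc{random oracle} model is $(1+o(1))(H_0/I_0)z_\delta^2/\epsilon^2$ bits, provided that $\delta$ is bounded away from 1 and $\log\log U\ll z_\delta^2/\epsilon^2\ll U$, where $U$ is the size of the universe.
\end{itemize}
\end{abstract}

\setcounter{section}{-1}
\section{Preamble}

A mergeable sketch is a semilattice, and semilattices are plentiful. One could hash elements to vectors and remember their span, or hash them to edges and remember the connected components, or hash them to overlapping groups of bits as in a Bloom filter. Flajolet and Martin~\cite{FM85} chose the plainest option, independent bits under OR. This paper shows that, for counting distinct elements, none of the alternatives improves even the leading constant.

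\section{Introduction}

The space needed to approximate the number of distinct elements in a multiset is known up to constant factors~\cite{IW03,KNW10,JW13,Bla20}. Pettie and Wang~\cite{PW21} asked for the constant. They showed that an entropy-compressed version of \PCSA, called \fishmonger, attains standard error $1/\sqrt m$ with $(1+o(1))(H_0/I_0)m$ bits, where
\[
H_0=\frac1{\ln2}+\sum_{k\ge1}\frac1k\log_2\Big(1+\frac1k\Big)\approx3.25724
\qquad\text{and}\qquad I_0=\frac{\pi^2}{6}.
\]
Their matching lower bound covers a subclass of the mergeable sketches. They conjectured that it holds for the whole class.

\paragraph{Random Oracle Model.} An algorithm has free access to a random seed $\omega$ of unlimited size, which is independent of the input. A uniformly random hash function is one example.

\paragraph{Problem Definition.} The input is a set $A\subseteq[U]$. The algorithm stores a state $S_\omega(A)$ and reports an estimate $\hat n$ of $|A|$ that depends only on $\omega$ and the state. It is \emph{$(\epsilon,\delta)$-approximate} if $\Pr(|\hat n-|A||>\epsilon|A|)\le\delta$ for every $A$. It \emph{uses $k$ bits} if, for each $\omega$, the states are given prefix-free encodings, and for every $A$ the encoding of $S_\omega(A)$ has expected length at most $k$. Fixed-size sketches are a special case.

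\subsection{Mergeability}

An algorithm is \emph{mergeable} if $S_\omega(A\cup A')$ is determined by $\omega$, $S_\omega(A)$ and $S_\omega(A')$. For fixed $\omega$, the rule $S_\omega(A)\vee S_\omega(A')=S_\omega(A\cup A')$ then defines a commutative, associative and idempotent operation on the states. We assume nothing else about the design.

\subsection{The \Dartboard{} Model}

In the \Dartboard{} model~\cite{Tin14,PW21}, the hash values are grouped into \emph{cells} and each new element throws a dart at a random cell. A cell is \emph{occupied} if hitting it would leave the state unchanged, and \emph{free} otherwise. In \PCSA{} only the cells that were hit are occupied. In general, darts in some cells may force other cells to be occupied.

A sketch is \emph{linearizable}~\cite{PW21} if its cells can be ordered so that each cell is occupied exactly when it is hit or is forced by earlier cells. The chain rule then splits entropy and Fisher information into one term per cell. Cyclic dependencies destroy this decomposition. They already occur in a sketch with three cells, any two of which force the third.

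\subsection{New Results}

Table~\ref{tab:bounds} compares our lower bounds with earlier ones.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|}
\multicolumn{1}{l}{\sc Lower Bound}&\multicolumn{1}{l}{\sc Sketches}&\multicolumn{1}{l}{\sc Bits}&\multicolumn{1}{l}{\sc Guarantee}\\\hline
Indyk \& Woodruff~\cite{IW03}&all&$\Omega(\epsilon^{-2})$&$(\epsilon,O(1))$-approx.\\\hline
Jayram \& Woodruff~\cite{JW13}&all&$\Omega(\epsilon^{-2}\log\delta^{-1})$&$(\epsilon,\delta)$-approx.\\\hline
Pettie \& Wang~\cite{PW21}&linearizable&$(H_0/I_0)m$&Fisher information $m$\\\hline
Jiang, Wang \& Yao~\cite{JWY26}&linearizable, fixed size&$\approx2.459m$&Fisher information $m$\\\hline\hline
{\bf new}&mergeable&$(H_0/I_0)m$&Fisher information $m$\\\hline
{\bf new}&mergeable&$(H_0/I_0)m$&mean square error $1/m$\\\hline
{\bf new}&mergeable&$(H_0/I_0)z_\delta^2/\epsilon^2$&$(\epsilon,\delta)$-approx.\\\hline
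\end{tabular}
\caption{\small Space lower bounds, with $1-o(1)$ factors omitted. Errors are relative and Fisher information is normalized.}\label{tab:bounds}
\end{table}

\begin{enumerate}
\item[(1)] Every weakly scale-invariant mergeable sketch has \fish-number at least $H_0/I_0$ (Corollary~\ref{cor:fish}). This is the conjecture of~\cite{PW21}. Scale-invariance is needed only to define the \fish-number. If a mergeable sketch has entropy at most $\tilde H$ and normalized information at least $\tilde I$ at all cardinalities in $[\alpha,e^d\alpha]$, then
\[
\frac{\tilde H}{\tilde I}\ \ge\ \frac{d-1}{d+9}\cdot\frac{H_0}{I_0}.
\]
The corresponding bound of~\cite[Theorem 6]{PW21} assumes linearizability, needs the entropy bound at all cardinalities, and is vacuous for $d\le4096$.

\item[(2)] Let $N$ be the expected number of state changes over the lifetime of a finite mergeable sketch. Let $H(\lambda)$ and $J(\lambda)$ be its entropy and normalized information at cardinality $\lambda$. Then
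\[
\frac1{I_0}\int_0^\infty J(\lambda)\dl\ \le\ N\ \le\ \frac1{H_0}\int_0^\infty H(\lambda)\dl ,
\]
and the two ends are equal only when the sketch consists of independent bits (Theorem~\ref{thm:unique}).

\item[(3)] For a mergeable algorithm using $(H_0/I_0)m$ bits, the relative error of \emph{any} estimator has tails asymptotically at least as heavy as those of a Gaussian of variance $1/m$ (Theorem~\ref{thm:gauss}). This determines the leading constant in the space needed for an $(\epsilon,\delta)$-guarantee, including when $\delta\to0$ (Corollary~\ref{cor:space}).
\end{enumerate}

We replace the chain rule over cells by a decomposition over \emph{time}. For the entropy, we charge each dart for the information that it leaves in the final state. For the Fisher information, we simulate a larger cardinality by throwing extra darts only at cells that are still free, and we bound the statistical cost of doing so. Each argument gives an inequality with one term per cell and needs no ordering of the cells. We then show that the extremal cell is one that becomes occupied at an exponentially distributed time.

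\subsection{Related Work}

The closest work is~\cite{PW21}, from which we take the model, the constants, and the idea of following one cell through all scales. The efficiency of compressed \PCSA{} was observed experimentally by Lang~\cite{Lan17}. The free area of a sketch governs the non-mergeable estimators of Cohen~\cite{Coh15} and Ting~\cite{Tin14}. Pettie, Wang and Yin~\cite{PWY21} compared it with the entropy for linearizable sketches, and our Theorem~\ref{thm:entropy} extends that comparison. Recently Jiang, Wang and Yao~\cite{JWY26} showed that a hard limit on the number of states raises the optimal constant for linearizable sketches to about $2.459$. Their bound concerns a different cost measure and also relies on linearizability.

Several of our tools come from other fields. Lemma~\ref{lem:ifra} is a case of a theorem of Birnbaum, Esary and Marshall~\cite{BEM66} in reliability theory. The identity behind Lemma~\ref{lem:cellentropy} is of a kind familiar from the Poisson channel~\cite{Kab78}. The equation and control in Section~\ref{sect:fisher} are those of the position targeting problem studied by Ankirchner, Jeanblanc and Kruse~\cite{AJK14} and Kruse and Popier~\cite{KP16}. Their use here is similar in spirit to the O'Donnell--Servedio inequality for decision trees~\cite{OS07}. Section~\ref{sect:space} follows the Bayesian approach to local minimax bounds~\cite{vdV98}. We prove the versions that we need.

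\subsection{Organization}

Section~\ref{sect:prelim} fixes the model. Sections~\ref{sect:entropy} and~\ref{sect:fisher} compare entropy and Fisher information, respectively, with the number of state changes. Section~\ref{sect:main} deduces the conjecture and the uniqueness of \PCSA. Section~\ref{sect:space} treats arbitrary estimators, and Section~\ref{sect:conclusion} lists what remains open. The proofs of the technical lemmas are in the appendices.

\section{Preliminaries}\label{sect:prelim}

\subsection{Poissonization}

As in~\cite{PW21}, darts arrive by a Poisson process and the cardinality $\lambda$ plays the role of time. Section~\ref{sect:space} returns to actual sets. The following definition includes the idealized sketches of~\cite{PW21} that have infinitely many cells.

\begin{definition}\label{def:sketch}
A \emph{mergeable sketch} is a countable set $\cS$ with a commutative, associative, idempotent operation $\vee$, together with distributions $(P_\lambda)_{\lambda>0}$ on $\cS$ such that $S\vee S'\sim P_{\lambda+\nu}$ whenever $S\sim P_\lambda$ and $S'\sim P_\nu$ are independent. We write $s\le s'$ if $s\vee s'=s'$.
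\end{definition}

\begin{definition}
A \emph{finite sketch} has a finite state space with a least state $\bot$, and a set of \emph{cells} $x\in\cS\setminus\{\bot\}$ with areas $p_x>0$. The cells receive darts by independent Poisson processes of rates $p_x$. The state $S_t$ is the join of the cells hit by time $t$, and $P_t$ is its law. Cell $x$ is \emph{occupied} in $s$ if $x\le s$, and \emph{free} otherwise.
\end{definition}

Every mergeable \Dartboard{} sketch with finitely many cells has this form: identify each cell with the state that one dart in it produces, combine cells that produce the same state, and drop those that produce $\bot$. The areas need not sum to 1.

Let $a(s)=\sum_{x\not\le s}p_x$ be the free area of $s$. We have $S_\lambda\le s$ exactly when no dart hits a cell that is free in $s$. Hence
\begin{equation}\label{eq:cdf}
\Pr(S_\lambda\le s)=e^{-\lambda a(s)}.
\end{equation}
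Define
\[
\pi_x(\tau,s)=\Pr(x\not\le s\vee S_\tau),\qquad \pi_x(\tau)=\pi_x(\tau,\bot),\qquad
\kappa(\lambda)=\lambda\,\E a(S_\lambda)=\lambda\sum_xp_x\pi_x(\lambda).
\]
The expected number of state changes during $[\alpha,\beta]$ is
\[
N(\alpha,\beta)=\int_\alpha^\beta\kappa(\lambda)\dl=\sum_xp_x\int_\alpha^\beta\pi_x(\lambda)\,d\lambda .
\]

We use two standard facts about point processes~\cite{Bre81}. Let $\theta_x(t)\ge0$ be bounded and predictable on $[0,\lambda]$, and for $u\ge0$ put
\begin{equation}\label{eq:lr}
\Lambda(u)=\prod_x\Big(e^{-up_x\int_0^\lambda\theta_x(t)dt}\prod_{\text{darts in $x$, at times $t\le\lambda$}}(1+u\theta_x(t))\Big).
\end{equation}
First, $\Lambda(u)$ has mean 1, and it is the density of a law $Q_u$ under which cell $x$ receives darts with intensity $p_x(1+u\theta_x(t))$. Second, $\E\Lambda'(0)^2=\sum_xp_x\E\int_0^\lambda\theta_x^2\,dt$.

\subsection{Entropy, Fisher Information, and \fish{} Numbers}

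The entropy and the normalized Fisher information of a sketch are
\[
H(\lambda)=-\sum_sP_\lambda(s)\log_2P_\lambda(s),\qquad
J(\lambda)=\lambda^2\sum_{s:P_\lambda(s)>0}\frac{(\partial_\lambda P_\lambda(s))^2}{P_\lambda(s)}.
\]
A sketch is \emph{weakly scale-invariant} with base $q>1$ if $H(q\lambda)=H(\lambda)$ and $J(q\lambda)=J(\lambda)$ for all $\lambda$. Its \emph{\fish-number} is then $\int_0^1H(q^r)dr\big/\int_0^1J(q^r)dr$.

For a finite sketch, (\ref{eq:cdf}) gives $P_\lambda(s)\le e^{-\lambda a(s)}$, and so
\begin{equation}\label{eq:kH}
\kappa(\lambda)\le H(\lambda)\ln2 .
\end{equation}
For $z>0$ define
\[
\ell(z)=-\ln(1-e^{-z}),\qquad b(z)=e^{-z}+\frac{1-e^{-z}}{z}\ell(z),\qquad c(z)=\frac{z}{e^z-1}.
\]
A bit that equals 0 with probability $e^{-z}$, where $z=p\lambda$, has entropy $zb(z)$ nats and normalized information $zc(z)$. By~\cite[Lemma 3]{PW21},
\begin{equation}\label{eq:const}
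\int_0^\infty b(z)\,dz=h_0:=H_0\ln2\approx2.2577,\qquad\int_0^\infty c(z)\,dz=I_0 .
\end{equation}

\subsection{A Minimum Principle}

Fix a finite sketch. For a function $f(\tau,s)$, where $\tau$ is the time remaining, let
\[
\cL f(\tau,s)=\sum_yp_y\big(f(\tau,s\vee y)-f(\tau,s)\big),\qquad\cD f=\partial_\tau f-\cL f.
\]
The operator $\cL$ generates the Markov chain $(S_t)$. Thus $\cD\pi_x=0$, and for $f$ continuously differentiable in $\tau>0$,
\begin{equation}\label{eq:dynkin}
\frac{d}{dt}\E f(\lambda-t,S_t)=-\E(\cD f)(\lambda-t,S_t).
\end{equation}

\begin{lemma}\label{lem:min}
Let $f$ be continuously differentiable in $\tau\in(0,\tau_1)$, with $\lim_{\tau\to0}f(\tau,s)\ge0$ for all $s$. Suppose that for each $s$, either $f(\cdot,s)=0$, or $\cD f\ge kf$ at $s$ for a continuous function $k(\cdot,s)$ that is bounded above near $0$. Then $f\ge0$.
\end{lemma}
\begin{proof}
Use downward induction on $s$. If $f\ge0$ at all larger states, then $\cL f\ge-a(s)f$ at $s$, so $\partial_\tau f\ge(k-a(s))f$. Hence $f(\tau,s)\ge f(\sigma,s)\exp\int_\sigma^\tau(k-a(s))$ for $\sigma<\tau$. The exponential stays bounded as $\sigma\to0$.
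\end{proof}

\section{Entropy and State Changes}\label{sect:entropy}

In this section we show that a finite sketch pays at least $H_0$ bits of aggregate entropy for each state change.

\begin{theorem}\label{thm:entropy}
For every finite sketch and all $0<\alpha<\beta$,
\[
\int_\alpha^\beta H(\lambda)\dl\ \ge\ H_0N(\alpha,\beta)-3H(\alpha).
\]
Moreover, $\int_0^\infty H(\lambda)\,d\lambda/\lambda\ge H_0N(0,\infty)$.
\end{theorem}

\subsection{The Contribution of One Cell}

Let $R_x(\lambda)=-\ln\pi_x(\lambda)$. This function is smooth, with $R_x(0)=0$ and $R_x'(0)=\sum_{y\ge x}p_y>0$. It is linear in \PCSA, and in general it grows at least linearly.

\begin{lemma}[cf.~\cite{BEM66}]\label{lem:ifra}
$R_x(\lambda)/\lambda$ is non-decreasing.
\end{lemma}
\begin{proof}
Write $\pi=\pi_x(\tau,s)$ and $\pi^y=\pi_x(\tau,s\vee y)\le\pi$. Let $f=-\tau\partial_\tau\pi+\pi\ln\pi$, with $0\ln0=0$. Then $f$ vanishes when $x\le s$, and it tends to 0 as $\tau\to0$. When $x$ is free in $s$, the equation $\cD\pi=0$ gives
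\[
\cD f=(\ln\pi)\cL\pi-\cL(\pi\ln\pi)=\sum_{y:\pi^y>0}p_y\pi^y\ln(\pi/\pi^y)\ge0 .
\]
By Lemma~\ref{lem:min}, $0\le f(\tau,\bot)=\pi_x(\tau)\big(\tau R_x'(\tau)-R_x(\tau)\big)$.
\end{proof}

For $0\le r<z$ let $\Phi(r,z)=e^{-r}\ell(z-r)$, and define
\[
B_x(\lambda)=\frac1\lambda\int_0^\lambda\Phi(R_x(t),R_x(\lambda))\,dt .
\]

\begin{lemma}\label{lem:cellentropy}
$H(\lambda)\ln2\ge\lambda\sum_xp_xB_x(\lambda)$.
\end{lemma}
\begin{proof}
Let $P_s^\tau$ be the law of $s\vee S_\tau$ and let $f(\tau,s)$ be its entropy in nats. Since $\partial_\tau P_s^\tau=\sum_xp_x(P_{s\vee x}^\tau-P_s^\tau)$,
\[
\partial_\tau f(\tau,s)=\sum_xp_x\Big(-\sum_{s'}P_{s\vee x}^\tau(s')\ln P_s^\tau(s')-f(\tau,s)\Big).
\]
In other words $\cD f=\sum_xp_xD(P^\tau_{s\vee x}\|P^\tau_s)$, where $D$ is the KL-divergence. As $f(0,\cdot)=0$, integrating (\ref{eq:dynkin}) gives
\begin{equation}\label{eq:entropyid}
H(\lambda)\ln2=\sum_xp_x\int_0^\lambda\E\,D\big(P^{\lambda-t}_{S_t\vee x}\,\big\|\,P^{\lambda-t}_{S_t}\big)\,dt .
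\end{equation}
The law $P^\tau_{s\vee x}$ is supported on the states in which $x$ is occupied. Therefore
\begin{equation}\label{eq:kl}
D(P^\tau_{s\vee x}\|P^\tau_s)\ge-\ln(1-\pi_x(\tau,s)),
\end{equation}
with equality only if $P^\tau_{s\vee x}$ is $P_s^\tau$ conditioned on $x$ being occupied.

The variable $\pi_x(\lambda-t,S_t)$ has mean $\pi_x(\lambda)$. It vanishes unless $x$ is free in $S_t$, an event of probability $\pi_x(t)$. By Jensen's inequality conditioned on that event,
\[
\E\big[-\ln(1-\pi_x(\lambda-t,S_t))\big]\ge-\pi_x(t)\ln\Big(1-\frac{\pi_x(\lambda)}{\pi_x(t)}\Big)=\Phi(R_x(t),R_x(\lambda)).\qedhere
\]
\end{proof}

\subsection{Aggregating over Time}

What remains is an inequality about the single function $R_x$. Write $\Phi_1=\partial_r\Phi$ and define
\[
\Theta(r,z)=\int_0^ry\,\Phi_1(y,z)\,dy,\qquad V(r)=\int_0^r\big(b(z)-h_0e^{-z}\big)dz,\qquad W(r)=V(r)-rV'(r).
\]
Lemma~\ref{lem:calc} is proved in Appendix~\ref{app:entropy}.

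\begin{lemma}\label{lem:calc}
The following hold for $0<r<z$.
\begin{enumerate}
\item[(i)] $\int_0^z\Phi(y,z)dy=zb(z)$, and $b(z)\le2\ell(z)$.
\item[(ii)] $\Phi_1(r,z)>0$, and $z\Phi_1(r,z)$ is decreasing in $z$.
\item[(iii)] $0\le V(r)\le2r\ell(r)$.
\item[(iv)] $\int_r^\infty\Theta(r,z)\,dz/z<W(r)$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:onecell}
For every cell $x$ and all $0<\alpha<\beta$,
\[
\int_\alpha^\beta(B_x-h_0\pi_x)\,d\lambda\ge-3\alpha B_x(\alpha).
\]
Moreover $\int_0^\infty B_x\,d\lambda\ge h_0\int_0^\infty\pi_x\,d\lambda$, and this inequality is strict unless $R_x$ is linear.
\end{lemma}
\begin{proof}
Drop the subscript $x$ and let $\rho(\lambda)=\lambda/R(\lambda)$. By Lemma~\ref{lem:ifra}, $\rho'\le0$ and $R'/R\ge1/\lambda$. Fix $\lambda$ and put $z=R(\lambda)$. Two integrations by parts give
\begin{align}
\int_0^\lambda|\rho'(t)|\,\Theta(R(t),z)\,dt
&=\int_0^\lambda\big(t-\rho(\lambda)R(t)\big)\frac{d}{dt}\Phi(R(t),z)\,dt\nonumber\\
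&=\int_0^\lambda\big(\rho(\lambda)R'(t)-1\big)\Phi(R(t),z)\,dt
\ =\ \lambda\big(b(z)-B(\lambda)\big).\label{eq:loss}
\end{align}
The boundary terms vanish because $\Phi$ and $\Theta$ have only logarithmic singularities at $t=\lambda$. The last step uses Lemma~\ref{lem:calc}(i).

Differentiating $\rho R=\lambda$ gives $\rho R'=1-\rho'R$, and hence
\[
b(R)-h_0\pi=V'(R)=\big(\rho V(R)\big)'+|\rho'|\,W(R).
\]
We combine this with (\ref{eq:loss}) and exchange the order of integration to get
\begin{align}
\int_\alpha^\beta(B-h_0\pi)\,d\lambda
=\Big[\rho V(R)\Big]_\alpha^\beta
&+\int_\alpha^\beta|\rho'(t)|\Big(W(R(t))-\int_t^\beta\Theta(R(t),R(\lambda))\dl\Big)dt\nonumber\\
&-\int_\alpha^\beta\int_0^\alpha|\rho'(t)|\,\Theta(R(t),R(\lambda))\,dt\,\dl.\label{eq:three}
\end{align}
Let $r=R(\alpha)$. Since $\Phi_1>0$, we have $B(\alpha)\ge\Phi(0,r)=\ell(r)$. We bound the three terms in turn.

The first term is at least $-\rho(\alpha)V(r)\ge-2\alpha\ell(r)$, by Lemma~\ref{lem:calc}(iii).

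In the second term, $d\lambda/\lambda\le dR/R$, so the expression in parentheses is at least
\begin{equation}\label{eq:gap}
W(R(t))-\int_{R(t)}^\infty\Theta(R(t),z)\frac{dz}{z}.
\end{equation}
This is positive by Lemma~\ref{lem:calc}(iv).

For the third term, let $t<\alpha\le\lambda$. Lemmas~\ref{lem:calc}(ii) and~\ref{lem:ifra} give
\[
\Theta(R(t),R(\lambda))\le\frac{r}{R(\lambda)}\Theta(R(t),r)\le\frac\alpha\lambda\Theta(R(t),r).
\]
By (\ref{eq:loss}) at time $\alpha$, the double integral is then at most $\alpha(b(r)-B(\alpha))\le\alpha\ell(r)$.

Thus (\ref{eq:three}) is at least $-3\alpha\ell(r)\ge-3\alpha B(\alpha)$. Finally, let $\alpha\to0$ and $\beta\to\infty$. Since $\alpha\ell(R(\alpha))\to0$, the integral $\int_0^\infty(B-h_0\pi)$ is at least the integral of $|\rho'|$ against (\ref{eq:gap}). That is positive unless $\rho$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
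Multiply the inequalities of Lemma~\ref{lem:onecell} by $p_x/\ln2$ and sum over $x$. Apply Lemma~\ref{lem:cellentropy} under the integral and at $\lambda=\alpha$.
\end{proof}

\begin{rem}
In the framework of~\cite{PWY21}, the non-mergeable martingale estimator has limiting relative variance $1/(2\kappa)$. Theorem~\ref{thm:entropy} extends their bound $H_0/2$ on the aggregate ratio $H/(2\kappa)$ from linearizable sketches to all finite mergeable ones.
\end{rem}

\section{Fisher Information and State Changes}\label{sect:fisher}

In this section we show that each state change yields at most $I_0$ units of aggregate Fisher information.

To turn $P_\lambda$ into $P_{\lambda+u}$ we could give every cell $u$ extra units of exposure to darts. Exposure spent on a cell that ends up occupied is wasted, so we prefer to wait and see. On the other hand, exposure delivered in a late burst is statistically conspicuous. The following function balances these two costs.

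\begin{lemma}\label{lem:G}
For each cell $x$ of a finite sketch there is a function $G=G_x:[0,\infty)\times\cS\to[0,1]$, continuous in $\tau$ and smooth for $\tau>0$, such that
\begin{equation}\label{eq:G}
\cD G=\frac{G(1-G)}{\tau}.
\end{equation}
It satisfies $G(\tau,s)=0$ if $x\le s$, and $G(\tau,s)=1-O(\tau)$ otherwise. Furthermore, for all $\tau\ge0$, all states $s$ and all cells $y$:
\begin{enumerate}
\item[(i)] $G(\tau,s\vee y)\le G(\tau,s)$.
\item[(ii)] $\displaystyle\int_\tau^\infty G(t,s)(1-G(t,s))\frac{dt}{t}\le\min\{G(\tau,s),\,I_0-1\}$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:fisher}. In \PCSA{} the solution at a state where $x$ is free is $c(p_x\tau)$, and the integral in (ii) at $\tau=0$ is exactly $I_0-1$. The content of (ii) is that in any other sketch $G$ falls from 1 to 0 at least as quickly, on a logarithmic time scale.

\subsection{Simulating a Larger Cardinality}

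Fix $\lambda$. For each cell $x$ and $t<\lambda$ define
\[
Y_x(\tau,s)=\frac{G_x(\tau,s)}{\tau},\qquad
X_x(t)=\exp\Big(-\int_0^tY_x(\lambda-v,S_v)dv\Big),\qquad
\theta_x(t)=Y_x(\lambda-t,S_{t-})X_x(t).
\]
Here $X_x(t)$ is the fraction of the extra exposure not yet delivered, and $\theta_x$ is the rate of delivery. By (\ref{eq:G}),
\begin{equation}\label{eq:Y}
\cD Y_x=-Y_x^2 .
\end{equation}
While $x$ is free we have $Y_x(\tau,\cdot)\ge1/\tau-O(1)$, so $X_x(t)=O(\lambda-t)$. Once $x$ is occupied, $\theta_x=0$. Hence $\theta_x$ is bounded and predictable, and
\begin{equation}\label{eq:deliver}
\int_0^\lambda\theta_x(t)\,dt=1\qquad\text{whenever $x$ is free in $S_\lambda$.}
\end{equation}
Let $\Lambda(u)$ and $Q_u$ be given by (\ref{eq:lr}) for these $\theta_x$, and define
\[
\bar J(\lambda)=\lambda\sum_xp_xG_x(\lambda,\bot).
\]

\begin{lemma}\label{lem:tilt}
For every $u\ge0$, the law of $S_\lambda$ under $Q_u$ is $P_{\lambda+u}$, and
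\[
\sum_xp_x\E_{Q_u}\int_0^\lambda\theta_x^2\,dt\le\bar J(\lambda)/\lambda^2 .
\]
Consequently $J(\lambda)\le\bar J(\lambda)$.
\end{lemma}
\begin{proof}
Fix a state $s$. Under the original law, condition on $S_\lambda\le s$, that is, on no dart hitting a cell that is free in $s$. Those cells are then free in $S_\lambda$. By (\ref{eq:deliver}), their factors in (\ref{eq:lr}) multiply to $e^{-ua(s)}$. The other cells still receive independent Poisson darts, and their $\theta_x$ are still predictable, so the product of their factors has conditional mean 1. With (\ref{eq:cdf}) this gives
\[
Q_u(S_\lambda\le s)=e^{-(\lambda+u)a(s)}.
\]
These numbers determine the law of $S_\lambda$, by upward induction on $s$. So that law is $P_{\lambda+u}$.

Next consider the non-negative process $X_x(t)^2Y_x(\lambda-t,S_t)$. Under $Q_0$ its drift is $X_x^2(-2Y_x^2-\cD Y_x)$, which equals $-\theta_x^2$ by (\ref{eq:Y}). Under $Q_u$ darts arrive faster, and by Lemma~\ref{lem:G}(i) a dart cannot increase $Y_x$. So the drift is at most $-\theta_x^2$. It follows that $\E_{Q_u}\int_0^\lambda\theta_x^2dt\le Y_x(\lambda,\bot)$, and we sum over $x$ with weights $p_x$.

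Finally, differentiate $P_{\lambda+u}(s)=\E[\Lambda(u)\one(S_\lambda=s)]$ at $u=0$. We may do so under the expectation because the $\theta_x$ are bounded. By Cauchy--Schwarz,
\[
\frac{J(\lambda)}{\lambda^2}=\sum_s\frac{\E[\Lambda'(0)\one(S_\lambda=s)]^2}{P_\lambda(s)}\le\E\Lambda'(0)^2\le\frac{\bar J(\lambda)}{\lambda^2}.\qedhere
\]
\end{proof}

\subsection{Aggregating over Time}

\begin{theorem}\label{thm:fisher}
For every finite sketch and all $0<2\alpha<\beta$,
\[
\int_{2\alpha}^\beta J(\lambda)\dl\ \le\ \int_{2\alpha}^\beta\bar J(\lambda)\dl\ \le\ I_0N(2\alpha,\beta)+4\kappa(\alpha).
\]
In particular, $\int_0^\infty J(\lambda)\,d\lambda/\lambda\le I_0N(0,\infty)$.
\end{theorem}
\begin{proof}
The first inequality is Lemma~\ref{lem:tilt}. For the second, fix $x$ and let $F=G(1-G)/\tau$. By (\ref{eq:dynkin}) and (\ref{eq:G}),
\[
G(\lambda,\bot)=\pi_x(\lambda)+\int_0^\lambda\E F(\lambda-t,S_t)\,dt .
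\]
Integrate over $\lambda\in[2\alpha,\beta]$ and exchange the integrals. For $t\ge2\alpha$, Lemma~\ref{lem:G}(ii) at $\tau=0$ gives
\[
\int_t^\beta\E F(\lambda-t,S_t)\,d\lambda\le(I_0-1)\pi_x(t).
\]
For $t<2\alpha$, Lemma~\ref{lem:G}(ii) at $\tau=2\alpha-t$ gives
\[
\int_{2\alpha}^\beta\E F(\lambda-t,S_t)\,d\lambda\le\E G(2\alpha-t,S_t)\le G(2\alpha,\bot),
\]
where the last step uses (\ref{eq:dynkin}) and $\cD G\ge0$. Therefore
\[
\int_{2\alpha}^\beta G(\lambda,\bot)\,d\lambda\le I_0\int_{2\alpha}^\beta\pi_x(\lambda)\,d\lambda+2\alpha G(2\alpha,\bot).
\]
Since $\cD Y_x\le0$, we also have $Y_x(2\alpha,\bot)\le\E Y_x(\alpha,S_\alpha)\le\pi_x(\alpha)/\alpha$. So the last term is at most $4\alpha\pi_x(\alpha)$. Multiply by $p_x$ and sum over $x$. The final claim follows because $\kappa(\alpha)\to0$ as $\alpha\to0$.
\end{proof}

\section{A Sharp Lower Bound on Mergeable Sketches}\label{sect:main}

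\subsection{The Lower Bound}

\begin{theorem}\label{thm:main}
For every mergeable sketch and all $0<2\alpha<\beta$,
\begin{equation}\label{eq:main}
\frac{H_0}{I_0}\int_{2\alpha}^\beta J(\lambda)\dl\ \le\ \int_\alpha^\beta H(\lambda)\dl+9H(\alpha).
\end{equation}
For a finite sketch, the same holds with $\bar J$ in place of $J$.
\end{theorem}

No regularity conditions are needed. The next lemma, proved in Appendix~\ref{app:main}, shows that $J$ is defined almost everywhere on $[2\alpha,\beta]$ whenever the right side of (\ref{eq:main}) is finite.

\begin{lemma}\label{lem:countable}
Suppose that (\ref{eq:main}) holds for all finite sketches. Then for every mergeable sketch for which its right side is finite, each $P_\lambda(s)$ is absolutely continuous in $\lambda\in[2\alpha,\beta]$, and (\ref{eq:main}) holds.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:countable} we may assume that the sketch is finite. Theorems~\ref{thm:fisher} and~\ref{thm:entropy} and inequality (\ref{eq:kH}) give
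\[
\frac{H_0}{I_0}\int_{2\alpha}^\beta\bar J\,\dl
\le H_0N(\alpha,\beta)+\frac{4H_0}{I_0}\kappa(\alpha)
\le\int_\alpha^\beta H\,\dl+\Big(3+\frac{4h_0}{I_0}\Big)H(\alpha).
\]
To finish, note that $4h_0/I_0<5.5$ and $J\le\bar J$.
\end{proof}

\begin{cor}\label{cor:window}
Let $d>1$. If a mergeable sketch has $H(\lambda)\le\tilde H$ and $J(\lambda)\ge\tilde I>0$ for all $\lambda\in[\alpha,e^d\alpha]$, then $\tilde H/\tilde I\ge\frac{d-1}{d+9}\cdot H_0/I_0$.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:main}, $(H_0/I_0)(d-\ln2)\tilde I\le(d+9)\tilde H$.
\end{proof}

\begin{cor}\label{cor:fish}
Every weakly scale-invariant mergeable sketch has \fish-number at least $H_0/I_0$.
\end{cor}
\begin{proof}
We may assume $\int_0^1H(q^r)dr<\infty$. Choose $\alpha$ with $H(\alpha)<\infty$, divide (\ref{eq:main}) by $\ln\beta$, and let $\beta\to\infty$. By periodicity, the two sides tend to $(H_0/I_0)\int_0^1J(q^r)dr$ and $\int_0^1H(q^r)dr$.
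\end{proof}

\subsection{Uniqueness of \PCSA}

Call a finite sketch \emph{\PCSA-type} if no cell is at most the join of the other cells. Its state is then exactly the set of cells that were hit. The areas of the cells are arbitrary.

\begin{theorem}\label{thm:unique}
Every finite sketch satisfies
\[
\frac1{I_0}\int_0^\infty J(\lambda)\dl\ \le\ N(0,\infty)\ \le\ \frac1{H_0}\int_0^\infty H(\lambda)\dl .
\]
The two ends are equal if and only if the sketch is \PCSA-type.
\end{theorem}
\begin{proof}
The inequalities are in Theorems~\ref{thm:entropy} and~\ref{thm:fisher}. For a \PCSA-type sketch, (\ref{eq:const}) shows that all three quantities equal the number of cells.

Conversely, suppose that the right-hand inequality is an equality, and fix a cell $x$. By Lemma~\ref{lem:onecell}, $R_x$ is linear, so $\pi_x(\lambda)=\exp(-\lambda\sum_{y\ge x}p_y)$. This is also the probability that no cell $y\ge x$ has been hit, which is a necessary condition for $x$ to be free. Every set of cells has positive probability of being the set that was hit. Hence $x$ is at most the join of a set of cells only if that set contains some $y\ge x$.

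The inequality of Lemma~\ref{lem:cellentropy} must also be tight for almost all $\lambda$. The state $S_t=\bot$ has positive probability in (\ref{eq:entropyid}), so by continuity (\ref{eq:kl}) is tight at $s=\bot$ for all $\tau>0$. Thus the law of $x\vee S_\tau$ is the law of $S_\tau$ conditioned on $x\le S_\tau$. As $\tau\to0$, the probability of the state $x$ tends to 1 under the first law and to $p_x/\sum_{y\ge x}p_y$ under the second. So there is no cell $y>x$, and the sketch is \PCSA-type.
\end{proof}

\section{The Space Complexity of Mergeable Algorithms}\label{sect:space}

Through the Cram\'er--Rao inequality, a bound on Fisher information limits the variance of unbiased estimators. It does not yield Gaussian lower bounds on error probabilities. Lemma~\ref{lem:tilt} gives more, because it simulates a whole interval of cardinalities. We use it to handle arbitrary estimators on actual sets.

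Let $\Psi(z)=\Pr(|\mathcal N(0,1)|>z)$ and $z_\delta=\Psi^{-1}(\delta)$. The function $\Psi$ is log-concave with $\Psi(0)=1$, and $T\mapsto\Psi(\sqrt T)$ is convex and decreasing.

\subsection{The Distribution of the Error}

\begin{theorem}\label{thm:gauss}
For every $\eta\in(0,1)$ there is a $K$ with the following property. If a mergeable algorithm on $[U]$ uses $(H_0/I_0)m$ bits and $U\ge Km$, then there is a distribution on non-empty sets $A$ such that, for all $z\in[\eta,\sqrt m/K]$,
\[
\Pr\Big(\big|\hat n-|A|\big|>\frac{z}{\sqrt m}|A|\Big)\ \ge\ \Psi((1+\eta)z).
\]
\end{theorem}

\begin{proof}
Choose $0<\xi\le\eta/20$ so small that $(1-\xi)^2\ge\Psi(\eta^2/2)+\xi$. We take $K$ sufficiently large in terms of $\xi$ and $\eta$. Let $L=(U/m)^{1/3}\ge K^{1/3}$ and $\epsilon=z/\sqrt m\le1/K$.

\paragraph{Choosing a scale.}
Let $A_\nu$ contain each element of $[U]$ independently with probability $1-e^{-\nu/U}$. For fixed $\omega$, the state $S_\omega(A_\nu)$ is distributed as the time-$\nu$ state of a finite sketch in which each element supplies area $1/U$. Write $H_\omega$ and $\bar J_\omega$ for the quantities of that sketch. By the source coding theorem, $\E_\omega H_\omega(\nu)\le(H_0/I_0)m$ for all $\nu$.

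Average Theorem~\ref{thm:main} over $\omega$, with $\alpha=Lm$ and $\beta=U/L=L\alpha$. This shows that some $\lambda\in[2Lm,U/L]$ satisfies
\begin{equation}\label{eq:scale}
\E_\omega\bar J_\omega(\lambda)\le\frac{\ln L+9}{\ln L-\ln2}\,m\le(1+\xi)m .
\end{equation}
Draw $u$ uniformly from $\cU=[\xi\lambda,(\xi+\xi^2)\lambda]$ and let $A=A_{\lambda+u}$.

\paragraph{From estimating $|A|$ to estimating $u$.}
Let $n(u)=U(1-e^{-(\lambda+u)/U})$ be the mean of $|A|$ given $u$. On $\cU$ we have $Lm\le n(u)\le(1+2\xi)\lambda$ and $n'(u)\ge1/(1+\xi)$. By the Chernoff bound, $||A|-n(u)|\le\xi\epsilon n(u)$ except with probability $2e^{-\xi^2z^2L/3}$.

Let $\hat u\in\cU$ minimize $|n(\hat u)-\hat n|$. Suppose that the Chernoff estimate holds, so that $A\ne\emptyset$, and that $|\hat n-|A||\le\epsilon|A|$. Then
\[
|n(\hat u)-n(u)|\le|\hat n-n(u)|\le(1+2\xi)\epsilon n(u),
\qquad\text{so}\qquad|\hat u-u|\le w:=(1+6\xi)\epsilon\lambda .
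\]
Consequently
\begin{equation}\label{eq:depoisson}
\Pr\big(A\neq\emptyset\text{ and }|\hat n-|A||>\epsilon|A|\big)\ge\Pr(|\hat u-u|>w)-2e^{-\xi^2z^2L/3}.
\end{equation}

\paragraph{The posterior distribution of $u$.}
The estimate $\hat u$ depends only on $\omega$ and the state. By Lemma~\ref{lem:tilt}, we may generate the state by drawing a history of darts from the law $Q_u$ of the sketch selected by $\omega$. Given $\omega$ and the entire history, the density of $u$ on $\cU$ is proportional to $\Lambda(u)$. On $\cU$,
\[
-(\ln\Lambda)''(u)=\sum_{\text{darts}}\frac{\theta^2}{(1+u\theta)^2}\ \le\ T:=\sum_{\text{darts}}\frac{\theta^2}{(1+\xi\lambda\theta)^2},
\]
where $\theta=\theta_x(t)$ for a dart in cell $x$ at time $t$. Such darts have intensity $p_x(1+u\theta)\le(1+\xi)p_x(1+\xi\lambda\theta)$. Lemma~\ref{lem:tilt} and (\ref{eq:scale}) therefore give
\begin{equation}\label{eq:ET}
\E T\le(1+\xi)^2m/\lambda^2 .
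\end{equation}

Call $\hat u$ \emph{interior} if $[\hat u-w/\xi,\hat u+w/\xi]\subseteq\cU$. In that case $v\mapsto\Lambda(\hat u+v)e^{Tv^2/2}$ is log-convex on $[-w/\xi,w/\xi]$. Hence $(\Lambda(\hat u+v)+\Lambda(\hat u-v))e^{Tv^2/2}$ is even and convex, and so it is non-decreasing on $[0,w/\xi]$. The posterior probability that $|u-\hat u|>w$ is thus at least
\[
\frac{\int_w^{w/\xi}e^{-Tv^2/2}dv}{\int_0^{w/\xi}e^{-Tv^2/2}dv}
=\frac{\psi-\Psi(w\sqrt T/\xi)}{1-\Psi(w\sqrt T/\xi)}
\ge\frac{\psi-\psi^{1/\xi}}{1-\psi^{1/\xi}}\ge(1-\xi)\psi,
\qquad\text{where }\psi=\Psi(w\sqrt T).
\]
The first inequality uses the log-concavity of $\Psi$, and the second uses the concavity of $j\mapsto1-\psi^j$. If $T=0$, the left side equals $1-\xi$ and the same bound holds.

\paragraph{Averaging.}
Let $\mathcal E$ be the event that $\hat u$ is interior or $|\hat u-u|>w$. Outside $\mathcal E$, the point $u$ lies within $w+w/\xi$ of an endpoint of $\cU$. This has probability $O(\epsilon/\xi^3)$, so $\Pr(\mathcal E)\ge1-\xi$ for large $K$. By Jensen's inequality conditioned on $\mathcal E$, and by (\ref{eq:ET}),
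\begin{align*}
\Pr(|\hat u-u|>w)&\ge(1-\xi)\,\E\big[\Psi(w\sqrt T)\one_{\mathcal E}\big]\\
&\ge(1-\xi)^2\,\Psi\Big(w\sqrt{\E T/(1-\xi)}\Big)
\ \ge\ (1-\xi)^2\,\Psi((1+\eta/2)z).
\end{align*}
The last step uses $(1+6\xi)(1+\xi)(1-\xi)^{-1/2}\le1+10\xi\le1+\eta/2$.

For $z\ge\eta$, log-concavity gives $\Psi((1+\eta)z)\le\Psi(\eta^2/2)\Psi((1+\eta/2)z)$. By the choice of $\xi$, it follows that
\[
\Pr(|\hat u-u|>w)\ge\Psi((1+\eta)z)+\xi\Psi(2z).
\]
Since $-\ln\Psi(2z)=O(1+z^2)$, for large $K$ we have $\xi\Psi(2z)\ge2e^{-\xi^2z^2L/3}$ for all $z\ge\eta$. So the left side of (\ref{eq:depoisson}) is at least $\Psi((1+\eta)z)$. Conditioning on $A\ne\emptyset$ only increases this probability.
\end{proof}

\begin{cor}
Let $m\to\infty$ and $U/m\to\infty$. Every mergeable algorithm using $(H_0/I_0)m$ bits has $\E(\hat n/|A|-1)^2\ge(1-o(1))/m$ on some input $A$.
\end{cor}
\begin{proof}
For the distribution of Theorem~\ref{thm:gauss},
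\[
m\,\E(\hat n/|A|-1)^2\ge\int_\eta^{\sqrt m/K}2z\Psi((1+\eta)z)\,dz.
\]
Let $m\to\infty$ and then $\eta\to0$. The right side tends to $\int_0^\infty2z\Psi(z)dz=1$.
\end{proof}

\subsection{A Matching Upper Bound}

The matching algorithm is essentially \fishmonger~\cite{PW21} with a variable-length encoding. The analysis in~\cite{PW21} concerns its standard error, so we give the routine tail estimate in Appendix~\ref{app:space}.

\begin{lemma}\label{lem:upper}
Fix $\delta_0<1$. Let $\epsilon\to0$, $\delta\le\delta_0$ and $m=z_\delta^2/\epsilon^2$. There is an $(\epsilon,\delta)$-approximate mergeable algorithm that uses $(1+o(1))(H_0/I_0)m+O(\log\log U)$ bits.
\end{lemma}

\begin{cor}\label{cor:space}
Fix $\delta_0<1$. Let $\epsilon\to0$ and $\delta\le\delta_0$, and suppose that $\log\log U\ll z_\delta^2/\epsilon^2\ll U$. The optimal number of bits used by an $(\epsilon,\delta)$-approximate mergeable algorithm is
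\[
(1+o(1))\,\frac{H_0}{I_0}\cdot\frac{z_\delta^2}{\epsilon^2}.
\]
If also $\delta\to0$, this equals $(1+o(1))(2H_0/I_0)\,\epsilon^{-2}\ln\delta^{-1}$.
\end{cor}
\begin{proof}
The upper bound is Lemma~\ref{lem:upper}. For the lower bound, fix any $\eta\in(0,1)$ with $\eta(1+2\eta)\le z_{\delta_0}$. Put $z=z_\delta/(1+2\eta)$ and $m=z^2/\epsilon^2$. For small $\epsilon$ we have $z\in[\eta,\sqrt m/K]$ and $U\ge Km$. By Theorem~\ref{thm:gauss}, an algorithm using $(H_0/I_0)m$ bits fails on some input with probability at least $\Psi((1+\eta)z)>\delta$. Now let $\eta\to0$.
\end{proof}

\section{Conclusion}\label{sect:conclusion}

The expected number of state changes separates the cost of a mergeable sketch from its value. Each change costs at least $H_0$ and is worth at most $I_0$, and independent bits meet both bounds. As a result, compressed \PCSA{} has the optimal leading constant among all mergeable sketches, under each of the usual measures of error.

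\medskip
Two questions remain open.
\begin{itemize}
\item Our constant is sharp for entropy and for expected size. If the number of states is strictly capped and mergeability must hold without exception, the optimal constant lies between our $1.98$ and the $2.459$ attained in~\cite{JWY26}. We do not know whether a non-linearizable sketch can go below $2.459$.
\item Without mergeability the constant $H_0/2\approx1.63$ is attainable~\cite{PWY21}. Our argument does not show that it is optimal for general streaming algorithms, since Lemma~\ref{lem:ifra} uses commutativity.
\end{itemize}

\begin{thebibliography}{99}
\small
\bibitem[AJK14]{AJK14} S. Ankirchner, M. Jeanblanc, and T. Kruse. BSDEs with singular terminal condition and a control problem with constraints. \emph{SIAM J. Control Optim.} 52:893--913, 2014.
\bibitem[BEM66]{BEM66} Z. W. Birnbaum, J. D. Esary, and A. W. Marshall. A stochastic characterization of wear-out for components and systems. \emph{Ann. Math. Statist.} 37:816--825, 1966.
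\bibitem[B{\l}a20]{Bla20} J. B{\l}asiok. Optimal streaming and tracking distinct elements with high probability. \emph{ACM Trans. Algorithms} 16, 2020.
\bibitem[Br\'e81]{Bre81} P. Br\'emaud. \emph{Point Processes and Queues: Martingale Dynamics}. Springer, 1981.
\bibitem[Coh15]{Coh15} E. Cohen. All-distances sketches, revisited: HIP estimators for massive graphs analysis. \emph{IEEE Trans. Knowl. Data Eng.} 27, 2015.
\bibitem[FM85]{FM85} P. Flajolet and G. N. Martin. Probabilistic counting algorithms for data base applications. \emph{J. Comput. Syst. Sci.} 31:182--209, 1985.
\bibitem[IW03]{IW03} P. Indyk and D. P. Woodruff. Tight lower bounds for the distinct elements problem. In \emph{FOCS}, 2003.
\bibitem[JW13]{JW13} T. S. Jayram and D. P. Woodruff. Optimal bounds for Johnson-Lindenstrauss transforms and streaming problems with subconstant error. \emph{ACM Trans. Algorithms} 9, 2013.
\bibitem[JWY26]{JWY26} B. Jiang, X. Wang, and T. Yao. Fixed-capacity limits of linearizable mergeable cardinality sketches: Tight bounds and CapPCSA. arXiv:2611.40912, 2026.
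\bibitem[Kab78]{Kab78} Yu. M. Kabanov. The capacity of a channel of the Poisson type. \emph{Theory Probab. Appl.} 23, 1978.
\bibitem[KNW10]{KNW10} D. M. Kane, J. Nelson, and D. P. Woodruff. An optimal algorithm for the distinct elements problem. In \emph{PODS}, 2010.
\bibitem[KP16]{KP16} T. Kruse and A. Popier. Minimal supersolutions for BSDEs with singular terminal condition and application to optimal position targeting. \emph{Stochastic Process. Appl.} 126:2554--2592, 2016.
\bibitem[Lan17]{Lan17} K. J. Lang. Back to the future: An even more nearly optimal cardinality estimation algorithm. arXiv:1708.06839, 2017.
\bibitem[OS07]{OS07} R. O'Donnell and R. A. Servedio. Learning monotone decision trees in polynomial time. \emph{SIAM J. Comput.} 37, 2007.
\bibitem[PW21]{PW21} S. Pettie and D. Wang. Information theoretic limits of cardinality estimation: Fisher meets Shannon. In \emph{STOC}, pages 556--569, 2021. Numbering refers to the full version, arXiv:2007.08051.
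\bibitem[PWY21]{PWY21} S. Pettie, D. Wang, and L. Yin. Non-mergeable sketching for cardinality estimation. In \emph{ICALP}, pages 104:1--104:20, 2021.
\bibitem[Tin14]{Tin14} D. Ting. Streamed approximate counting of distinct elements: Beating optimal batch methods. In \emph{KDD}, 2014.
\bibitem[vdV98]{vdV98} A. W. van der Vaart. \emph{Asymptotic Statistics}. Cambridge University Press, 1998.
\end{thebibliography}

\appendix

\section{Proofs from Section~\ref{sect:entropy}}\label{app:entropy}

\subsection{Proof of Lemma~\ref{lem:calc}}

\paragraph{Part (i).}
Let $h(z)=zb(z)=ze^{-z}+(1-e^{-z})\ell(z)$. Since $\ell'(z)=-1/(e^z-1)$, we have $h'=e^{-z}(\ell-z)$, and so $h'+h=\ell$. As $h(0^+)=0$, this gives $h(z)=\int_0^ze^{-y}\ell(z-y)dy$, which is the first claim. Also $b\le e^{-z}+\ell\le2\ell$.

For later use put $\mu=b-\ell$. The equation $h'+h=\ell$ can be rewritten as
\begin{equation}\label{eq:bode}
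b'(z)+b(z)=-\mu(z)/z .
\end{equation}

\paragraph{Part (ii).}
We have $\Phi_1(r,z)=e^{-r}\varphi(z-r)$, where
\[
\varphi(w)=\frac1{e^w-1}-\ell(w)=\int_w^\infty\frac{dy}{(e^y-1)^2}.
\]
The function $\chi(w)=w\varphi(w)=\int_1^\infty c(wy)^2y^{-2}dy$ is positive and decreasing, because $c$ is. Hence $z\Phi_1(r,z)=e^{-r}\frac{z}{z-r}\chi(z-r)$ is positive and decreasing in $z$.

By (i), $z\mu(z)=\int_0^z(\Phi(y,z)-\Phi(0,z))dy=\int_0^z(z-y)\Phi_1(y,z)dy$. That is,
\[
\mu(z)=\int_0^1e^{-zv}\chi(z(1-v))\,dv .
\]
So $\mu$ is also positive and strictly decreasing.

\paragraph{Part (iii).}
By (\ref{eq:bode}), $e^zb(z)$ is decreasing. So $V'=e^{-z}(e^zb-h_0)$ can change sign only from positive to negative. By (\ref{eq:const}), $V(0)=V(\infty)=0$. Hence $V\ge0$.

For $r\ge1$, use $b\ge e^{-z}$ and $h_0<3$ to get
\[
V(r)=\int_r^\infty(h_0e^{-z}-b)\,dz\le2e^{-r}\le2r\ell(r).
\]
For $r\le1$, use $b\le e^{-z}+\ell$, $h_0>2$ and $c(z)\le(1+z)e^{-z}$ to get
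\[
V(r)\le\int_0^r(\ell-e^{-z})\,dz=r\ell(r)+\int_0^r(c-e^{-z})\,dz\le r\ell(r)+r^2e^{-r}\le2r\ell(r).
\]

\paragraph{Part (iv).}
By (i), $\int_r^z\Phi(y,z)dy=e^{-r}h(z-r)$. Integrating by parts,
\[
\Theta(r,z)=r\Phi(r,z)-h(z)+e^{-r}h(z-r)=ze^{-r}b(z-r)-zb(z)-re^{-r}\mu(z-r).
\]
Since $V(r)=h_0e^{-r}-\int_r^\infty b$, it follows that
\[
\int_r^\infty\Theta(r,z)\frac{dz}z=V(r)-re^{-r}\int_r^\infty\mu(z-r)\frac{dz}z .
\]
So we must show that $\int_r^\infty\mu(z-r)\,dz/z>e^rV'(r)=e^rb(r)-h_0$. By the monotonicity of $\mu$ and by (\ref{eq:bode}),
\[
\int_r^\infty\mu(z-r)\frac{dz}z>\int_r^\infty\mu(z)\frac{dz}z=b(r)-\int_r^\infty b(z)\,dz .
\]
It remains to check that $f(r)=(e^r-1)b(r)+\int_r^\infty b$ is at most $h_0$. This holds because $f(0^+)=h_0$ and $f'=(e^r-1)(b'+b)<0$.\qed

\section{Proofs from Section~\ref{sect:fisher}}\label{app:fisher}

\subsection{Proof of Lemma~\ref{lem:G}}

Call a state \emph{free} if $x$ is free in it. Set $G=0$ on the other states, where (\ref{eq:G}) and both claims are then trivial.

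\paragraph{Existence.}
Put $F=1-G$, so that $F=1$ on the states that are not free. On the free states, (\ref{eq:G}) reads $\partial_\tau(\tau F)=F^2+\tau\cL F$. We solve it in the form
\[
F(\tau,s)=\frac1\tau\int_0^\tau\big(F(t,s)^2+t\,\cL F(t,s)\big)dt .
\]
Let $P=\sum_yp_y$. Consider continuous functions on $0\le\tau\le1/(2P)$ and the free states, with the norm $\sup|F(\tau,s)|/\tau$. The right side maps the ball of radius $P$ into the ball of radius $P/6+3P/4<P$, and it has Lipschitz constant at most $2/3$ there. So there is a local solution with $1-G=O(\tau)$. For $\tau>0$, equation (\ref{eq:G}) is a smooth system of ordinary differential equations, and we extend the solution to its maximal interval.

Apply Lemma~\ref{lem:min} to $G$ with $k=(1-G)/\tau$, and to $1-G$ with $k=-G/\tau$. This gives $0\le G\le1$, so the solution exists for all $\tau$. On free states $\partial_\tau G\ge-a(s)G$, so $G>0$ there.

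\paragraph{Part (i).}
Since $\vee$ is commutative and associative, $\cL$ commutes with the substitution $s\mapsto s\vee y$. Hence $f(\tau,s)=G(\tau,s)-G(\tau,s\vee y)$ satisfies
\[
\cD f=\frac{1-G(\tau,s)-G(\tau,s\vee y)}{\tau}\,f .
\]
The coefficient is bounded above on free states, $f$ vanishes on the other states, and $f(0,\cdot)\ge0$. By Lemma~\ref{lem:min}, $f\ge0$.

\paragraph{Comparison with \PCSA.}
With $c(0)=1$, the function $c$ is a smooth decreasing bijection from $[0,\infty)$ to $(0,1]$ with non-vanishing derivative. Define $g$ and $\gamma$ on $(0,1]$ by
\[
g(c(r))=r+c(r)-1,\qquad\gamma(v)=vg(v),
\]
and set $\gamma(0)=0$. The function $g$ is decreasing, because $r+c(r)=r/(1-e^{-r})$ is increasing. A direct calculation gives
\begin{equation}\label{eq:code}
rc'(r)=c(1-c-r)=-\gamma(c).
\end{equation}
Differentiating the definition of $g$ and using (\ref{eq:code}), we get
\[
-g'(c)\gamma(c)=r-\gamma(c)=(1-c)(1+g(c)).
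\]
Multiplying by $v=c(r)$,
\begin{equation}\label{eq:gode}
vg'(v)\gamma(v)+(1-v)(v+\gamma(v))=0 .
\end{equation}

Let $Z=-\tau\partial_\tau G$. We claim that
\begin{equation}\label{eq:sharp}
Z\ge\gamma(G).
\end{equation}
By (\ref{eq:G}), $-\tau\cL G=Z+G(1-G)$. Differentiating this in $\tau$ gives
\[
\tau\cD Z=2(1-G)Z+G(1-G).
\]
Fix a free state $s$. By (i) and the monotonicity of $g$, we have $\gamma(G(\tau,s\vee y))\ge g(G(\tau,s))\,G(\tau,s\vee y)$ for every $y$. So $\cL\gamma(G)\ge g(G)\cL G$, and
\[
\tau\cD\gamma(G)\le-\gamma'(G)Z+g(G)\big(Z+G(1-G)\big)=-Gg'(G)Z+(1-G)\gamma(G).
\]
Subtracting and applying (\ref{eq:gode}), we find that $\Delta=Z-\gamma(G)$ satisfies
\[
\tau\cD\Delta\ge\big(2(1-G)+Gg'(G)\big)\Delta .
\]
After division by $\tau$, the coefficient is at most $2(1-G)/\tau=O(1)$. The function $\Delta$ vanishes on the states that are not free. It tends to 0 as $\tau\to0$, because $Z=-\tau\cL G-G(1-G)\to0$ and $\gamma(1)=0$. Lemma~\ref{lem:min} now gives (\ref{eq:sharp}).

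\paragraph{Part (ii).}
Let $\Gamma(v)=\int_0^v\frac{1-w}{g(w)}dw$. The integrand tends to 1 as $w\to1$. By (\ref{eq:sharp}), on free states
\[
\frac{G(1-G)}{t}\le-\partial_t\Gamma(G),\qquad\text{and hence}\qquad\int_\tau^\infty G(1-G)\frac{dt}t\le\Gamma(G(\tau,s)).
\]
Since $r+2c(r)=r\coth(r/2)\ge2$, we have $g(w)\ge1-w$. So $\Gamma(v)\le v$. Finally, substituting $w=c(r)$ and using (\ref{eq:code}) and (\ref{eq:const}),
\[
\Gamma(v)\le\Gamma(1)=\int_0^\infty\frac{c(1-c)}{r}\,dr=\int_0^\infty(c+c')\,dr=I_0-1.\tag*{\qedsymbol}
\]

\section{Proofs from Section~\ref{sect:main}}\label{app:main}

\subsection{Proof of Lemma~\ref{lem:countable}}

We approximate the sketch by finite quotients. For a state $s$, Definition~\ref{def:sketch} shows that $f(\lambda)=P_\lambda\{s':s'\le s\}$ satisfies $f(\lambda+\nu)=f(\lambda)f(\nu)$. So $f$ is either identically zero or of the form $e^{-a\lambda}$. In the first case the state $s$ never occurs. Enumerate the remaining states as $s_1,s_2,\ldots$ and let
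\[
\phi_n(s)=\big(\one(s\not\le s_i)\big)_{i\le n}\in\{0,1\}^n .
\]
The map $\phi_n$ turns $\vee$ into bitwise OR. The images $P^{(n)}_\lambda$ of $P_\lambda$ therefore satisfy Definition~\ref{def:sketch}, and they converge to the point mass at $0$ as $\lambda\to0$.

The transition matrices of $v\mapsto v\vee S$, for $S\sim P_\lambda^{(n)}$, thus form a continuous matrix semigroup. Such a semigroup is differentiable at 0. Its generator is $\cL$ with areas $p_x=\lim_{\lambda\to0}P^{(n)}_\lambda(x)/\lambda$ for $x\ne0$. So $P^{(n)}$ is a finite sketch, whose cells are the $x$ with $p_x>0$. Its entropy is at most $H(\lambda)$.

Any two distinct states $s_i,s_j$ are separated by coordinate $i$ or coordinate $j$. Hence $f_{n,i}(\lambda)=P^{(n)}_\lambda(\phi_n(s_i))^{1/2}$ converges to $P_\lambda(s_i)^{1/2}$ for every $\lambda$. Let $M$ be $I_0/H_0$ times the right side of (\ref{eq:main}). For all $k\le n$, the finite case gives
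\[
\sum_{i\le k}\int_{2\alpha}^\beta4\lambda\,f_{n,i}'(\lambda)^2\,d\lambda\le M .
\]
Along a subsequence, the derivatives converge weakly in $L^2[2\alpha,\beta]$. It follows that each $P_\lambda(s_i)^{1/2}$ is absolutely continuous, with the weak limit as its derivative. By lower semicontinuity of the norm,
\[
\sum_{i\le k}\int_{2\alpha}^\beta4\lambda\big(\partial_\lambda P_\lambda(s_i)^{1/2}\big)^2d\lambda\le M.
\]
As $k\to\infty$, the left side tends to $\int_{2\alpha}^\beta J\,d\lambda/\lambda$.\qed

\section{Proofs from Section~\ref{sect:space}}\label{app:space}

\subsection{Proof of Lemma~\ref{lem:upper}}

Fix $\eta>0$, let $M=(1+\eta)^2m/I_0\to\infty$, and put $p_j=e^{-j/M}$ for $j\in\mathbb Z$. The seed gives each element a vector of independent bits, in which bit $j$ is 0 with probability $e^{-p_j}$. The state $(Z_j)$ is the OR of the vectors of the elements of $A$, so the algorithm is mergeable. The empty set is recognized by its all-zero state.

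If $|A|=n\ge1$, the $Z_j$ are independent with $\Pr(Z_j=0)=e^{-t_j}$, where $t_j=np_j$. Call this law $P_n$, and use the same formula for real $n$. The sums over $j$ below are Riemann sums of mesh $1/M$ in $\ln t$, with exponentially decaying integrands. The estimates are therefore uniform in $n$.

\paragraph{Space.}
By (\ref{eq:const}), $P_n$ has entropy $(1+o(1))MH_0$. Use a Shannon code for the uniform mixture of the all-zero state and the laws $P_\nu$ with $\nu=e^{i/M}$, $0\le i\le\lceil M\ln U\rceil$. One of these $\nu$ lies in $[n,e^{1/M}n]$. For that $\nu$, a bit-by-bit comparison gives $-\log P_\nu\le-e^{1/M}\log P_n$. The expected length is thus $(1+o(1))MH_0+O(\log M+\log\log U)$.

\paragraph{Error.}
Let $\hat n$ be the maximum likelihood estimate. It is the unique zero of
\[
\sigma(\nu)=\sum_jw(\nu p_j)\big(Z_j-1+e^{-\nu p_j}\big),\qquad\text{where }w(t)=\frac{t}{1-e^{-t}},
\]
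since $\sigma(\nu)/\nu$ is strictly decreasing and takes both signs. The algorithm fails only if $\sigma((1+\epsilon)n)>0$ or $\sigma((1-\epsilon)n)<0$.

Put $w_j=w((1\pm\epsilon)t_j)\le1+2t_j$. By (\ref{eq:const}), the sum $\sigma((1\pm\epsilon)n)$ has mean and variance
\[
\sum_jw_j\big(e^{-(1\pm\epsilon)t_j}-e^{-t_j}\big)=\mp(1+o(1))\epsilon MI_0,\qquad
\sum_jw_j^2\Var Z_j=(1+o(1))MI_0 .
\]
So its mean is $(1+\eta+o(1))z_\delta$ standard deviations from zero. Moreover $\sum_jw_j^3e^{w_j/4}\Var Z_j=O(M)$. By Taylor expansion, the centered sum therefore has cumulant generating function $(1+o(1))MI_0y^2/2$ for $y=o(1)$.

Passing to a subsequence, we may assume that $z_\delta$ is bounded or tends to infinity. If it is bounded, the central limit theorem bounds the failure probability by $\Psi((1+\eta)z_\delta)+o(1)<\delta$. If $z_\delta\to\infty$, the Chernoff bound with $y=\pm\epsilon$ bounds it by
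\[
2\exp\big(-(1+\eta+o(1))^2z_\delta^2/2\big)<\delta,
\]
because $\delta=\exp(-(1+o(1))z_\delta^2/2)$. Letting $\eta\to0$ slowly completes the proof.\qed

\end{document}
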